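\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{lemm}{Lemma}[section]
\newtheorem{theo}[lemm]{Theorem}
\newtheorem{prop}[lemm]{Proposition}
\newtheorem{rema}[lemm]{Remark}

\begin{document}

\title[Non-integral Diophantine dimension]{On Henselian fields of
non-integral Diophantine dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A field $E$ is of type $C_{\alpha}$, for a real number $\alpha \ge 0$,
if every form over $E$ of degree $d$ in more than $d^{\alpha}$
variables has a nontrivial zero. This paper shows that the least such
$\alpha$, the real Diophantine dimension $\delta(E)$, need not be an
integer. It constructs a Henselian field of characteristic zero and
cohomological dimension $1$ which is of type $C_{5/3}$ but not of type
$C_{1}$. It follows that every interval $(m, m+1)$, $m \in \mathbb N$,
contains a value of $\delta$. The proof rests on lower and upper
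bounds, in each degree, for the size of anisotropic systems of forms
over certain Henselian fields whose value groups are divisible by all
primes but one.
\end{abstract}

\maketitle

{\it Keywords:} Diophantine dimension, field of type $C_{\alpha}$,
Henselian field, anisotropic form, degree formula
\par\noindent
MSC (2020): 11E76, 12J10 (primary); 12G10, 14G05, 14K99 (secondary)

\section{\bf Introduction}

Let $E$ be a field. A form over $E$, or a system of forms, is called
anisotropic if it has no nontrivial zero with coordinates in $E$. Given
a real number $\alpha \ge 0$, we say that $E$ is of type $C_{\alpha}$
if $n \le d^{\alpha}$ whenever there is an anisotropic form over $E$ of
degree $d \ge 1$ in $n$ variables. The real Diophantine dimension
$\delta(E)$ is the infimum of these $\alpha$, and $\delta(E) = \infty$
if there are none. A finite infimum is attained. The integer-valued
Diophantine dimension ${\rm ddim}(E)$ is obtained by rounding
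$\delta(E)$ upwards. The basic results on these conditions are due to
Tsen \cite{Ts}, Lang \cite{La} and Nagata \cite{Na} (see also
\cite{Pf}, Ch.~5). Their proofs apply to real exponents and give the
following:

\medskip
(1.1) (a) $\delta(E) = 0$ if $E$ is algebraically closed, and
$\delta(E) \ge 1$ otherwise;
\par
(b) $\delta(E') \le \delta(E)$ for every algebraic extension $E'/E$,
and $\delta(E(t)) = \delta(E) + 1$ for an indeterminate $t$.

\medskip
In the classical examples $\delta$ is an integer or infinite. It equals
$1$ for finite fields, by Chevalley's theorem, and $m$ for function
fields in $m$ variables over an algebraically closed field. It is
infinite for formally real fields and for $p$-adic fields \cite{AK},
\cite{Al}.

Fields with less regular behaviour have been constructed in two ways.
The first uses valuations. Ax \cite{Ax1}, \cite{Ax2} found fields of
cohomological dimension $1$ with $\delta > 1$, and even with $\delta =
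\infty$. Chipchakov \cite{Ch2} found algebraic extensions of global and
local fields of dimension $\le 1$ which are not of type $C_{1}$.
Chipchakov and Paunov \cite{ChP} showed that ${\rm ddim}$ takes every
positive integral value on quasifinite fields. The second way uses
towers of function fields. It gave Merkurjev's fields of $u$-invariant
$6$ \cite{Me}, and the fields of cohomological dimension $1$ of
Colliot-Th\'el\`ene and Madore \cite{CM}, \cite{CT}, over which a cubic
surface, or a hypersurface of prime degree $p$ in $\mathbb P^{p}$, has
no zero-cycle of degree $1$.

Several of these constructions give a non-integral lower bound for
$\delta$, since a single anisotropic form is enough for that. An upper
bound has to cover the forms of all degrees, and we know of none, for
these or any other fields, that separates a non-integral lower bound
from the next integer. To our knowledge, the following old question of
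the Tsen--Lang theory has therefore remained open:

\medskip
(1.2) Is $\delta(E)$ an integer whenever it is finite? In particular,
is a field of type $C_{\alpha}$, for some $\alpha < 2$, necessarily of
type $C_{1}$?

\medskip
This paper answers both parts of (1.2) in the negative.

\section{\bf Statements of the main results}

By (1.1) (a), $\delta$ takes no value strictly between $0$ and $1$. Our
first main result shows that this is the only pair of consecutive
integers with this property:

\begin{theo}
\label{theo2.1}
For each integer $m \ge 1$, there exists a countable field $E_{m}$ of
characteristic zero such that
$$m + \log_{6}(3/2) \ \le \ \delta(E_{m}) \ \le \ m + 2/3.$$
In particular, $E_{1}$ is of type $C_{5/3}$ and is not of type $C_{1}$.
\end{theo}

The fields $E_{m}$ are rational function fields over $E_{1}$, and
$E_{1}$ is the case $q = 3$ of our second result. Its statement
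involves an invariant attached to each degree. For a field $E$ and $d
\in \mathbb N$, let $\nu_{E}(d)$ be the supremum of the ratios $n/R$,
taken over all anisotropic systems of $R \ge 1$ forms of degree $d$ in
$n$ variables over $E$. Thus $E$ is of type $C_{\alpha}$ if $\nu_{E}(d)
\le d^{\alpha}$ for all $d$. For a prime $p$, we write $d_{p}$ for the
greatest power of $p$ dividing $d$, and $\mathbb Z_{(p)}$ for the ring
of rational numbers with denominators prime to $p$.

\begin{theo}
\label{theo2.2}
Let $q$ be an odd prime and $r$ the least integer with $2^{r} > q$.
Then there exists a countable Henselian field $(K, v)$, with value
group $\mathbb Z_{(q)}$ and residue field of characteristic zero, which
has the following properties:
\par
{\rm (a)} $\nu_{K}(d) \le d \cdot \min\{d_{2}^{\,r}, d_{q}\}$, for
every $d \in \mathbb N$;
\par
{\rm (b)} There is an anisotropic form over $K$ of degree $2q$ in $3q$
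variables;
\par
{\rm (c)} $1 < \log_{2q}(3q) \le \delta(K) \le 2 - 1/(r+1)$;
\par
{\rm (d)} The absolute Galois group of $K$ has cohomological dimension
$1$, and the one of the residue field is a free pro-$2$-group.
\end{theo}

By (a), the field $K$ satisfies the $C_{1}$-condition in every degree
not divisible by $2q$. Since $q$ is arbitrary, the answer to the second
part of (1.2) stays negative if the $C_{1}$-condition is imposed in any
given finite set of degrees.

Our approach is modelled on Chipchakov's study \cite{Ch1} of Brauer
$p$-dimensions. There, the invariants of a Henselian field $(K, v)$ are
bounded from both sides in terms of the residue field and the groups
$v(K)/pv(K)$. These data are then prescribed separately for each prime
$p$, with a residue field of cohomological dimension $\le 1$ (see
\cite{Ch1}, Theorem~2.3, Lemma~3.1 and Sect.~6). We treat the numbers
$\nu_{K}(d)$ in the same way, assigning the prime $q$ to the value
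group and the prime $2$ to the residue field.

The Henselian fields we need are of the kind used by Ax \cite{Ax1}. For
a field $E$ of characteristic zero and $m \in \mathbb N$, let $E^{(m)}$
be the algebraic closure of $E(t)$ in $E((t^{1/m}))$, the roots
$t^{1/m}$ being chosen compatibly. For a prime $q$, put
$$\mathcal H_{q}(E) = \bigcup_{q \nmid m} E^{(m)}.$$
The $t$-adic valuation of $\mathcal H_{q}(E)$ is Henselian, with
residue field $E$ and value group $\mathbb Z_{(q)}$. Our third main
result gives the two-sided bounds:

\begin{theo}
\label{theo2.3}
Let $\Lambda$ be an algebraically closed field of characteristic zero,
$k$ an algebraic extension of the rational function field $\Lambda(y)$,
$q$ a prime, and $K = \mathcal H_{q}(k)$. Then, for every $d \in
\mathbb N$,
$$d_{q}\,\nu_{k}(d) \ \le \ \nu_{K}(d) \ \le \ d \cdot
\min\{\nu_{k}(d), d_{q}\}.$$
\end{theo}

The minimum appears because $K$ has transcendence degree $1$ over two
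different subfields, so Tsen's counting argument can be run in either
of the variables $t$ and $y$. In view of Theorem \ref{theo2.3}, it
remains to find a residue field $k$ for which $\nu_{k}(d)$ is bounded
by a power of $d_{2}$ while $\nu_{k}(2q) > 2$. We obtain it as a tower
of fields over which one torsor under a Jacobian stays nontrivial.
Building a tower around an obstruction is Merkurjev's method \cite{Me},
and the use of degree formulas to protect the obstruction is taken from
\cite{CM} and \cite{CT}. The published results on which our proofs
depend are stated as (3.1), (3.2) and (3.3). They are due to Levine and
Morel \cite{LM}, to Esnault, Levine and Wittenberg \cite{ELW}, and to
Graber, Harris, Mazur and Starr \cite{GHMS}.

Throughout, $\mathbb N$ is the set of positive integers, and the zero
polynomial is allowed as a member of a system of forms. A variety is an
integral separated scheme of finite type over a field, and subvarieties
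are closed. A resolution of a projective variety $Z$ is a birational
morphism $\widetilde Z \to Z$ from a smooth projective variety. The
index of a variety is the greatest common divisor of the degrees of its
closed points. We refer to \cite{Se} for Galois cohomology and to
\cite{Ha} for formal group laws.

Section 3 contains preliminaries on systems of forms and on algebraic
cobordism. Theorem \ref{theo2.3} is proved in Section 4. The residue
field is constructed in Section 5, and Theorems \ref{theo2.1} and
\ref{theo2.2} are deduced in Section 6.

\section{\bf Preliminaries}

The first two lemmas are classical (cf. \cite{La}, \cite{Na} and
\cite{Ax1}). We prove them because we need them in a fixed degree.

\begin{lemm}
\label{lemm3.1}
Let $E$ be a field and $d \in \mathbb N$. Then:
\par
{\rm (a)} $\nu_{E'}(d) \le \nu_{E}(d)$, for every algebraic extension
$E'/E$;
\par
{\rm (b)} $\nu_{E(t)}(d) \le d\,\nu_{E}(d)$.
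\end{lemm}

\begin{proof}
We may assume that $\nu_{E}(d) < \infty$. Consider an anisotropic
system of $R$ forms of degree $d$ in variables $X_{1}, \dots, X_{n}$.

(a) The coefficients lie in a subextension of $E'/E$ of some finite
degree $e$, over which the system is anisotropic too. Expanding the
variables and the forms in a basis of this subextension, we get an
anisotropic system over $E$ of $Re$ forms of degree $d$ in $ne$
variables. Hence $n/R \le \nu_{E}(d)$.

(b) We may assume that the coefficients are polynomials in $t$ of
degree $\le c$. Substitute $X_{i} = \sum_{j=0}^{M} X_{ij}t^{j}$ and
collect the powers of $t$. This gives an anisotropic system over $E$ of
$R(dM + c + 1)$ forms of degree $d$ in $n(M+1)$ variables. Therefore,
$n(M+1) \le \nu_{E}(d)R(dM + c + 1)$, and we let $M$ tend to infinity.
\end{proof}

\begin{lemm}
\label{lemm3.2}
Let $(L, v)$ be a valued field, and $E$ a subfield of its valuation
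ring which maps onto the residue field. Let $\pi_{1}, \dots, \pi_{s}
\in L^{\ast}$ have pairwise distinct values modulo $dv(L)$. If $f_{1},
\dots, f_{R}$ is an anisotropic system over $E$ of degree $d$ in $n$
variables, then the forms
$$g_{j} = \pi_{1}f_{j}(\mathbf X_{1}) + \dots + \pi_{s}f_{j}(\mathbf
X_{s}), \qquad j = 1, \dots, R,$$
in $s$ disjoint sets $\mathbf X_{i}$ of $n$ variables, form an
anisotropic system over $L$.
\end{lemm}

\begin{proof}
For $0 \neq x \in L^{n}$, let $v(x)$ be the least value of a coordinate
of $x$. Scaling $x$ and passing to residues, we see that $v(f_{j}(x))
\ge dv(x)$ for all $j$, with equality for at least one $j$. Now let
$x_{1}, \dots, x_{s} \in L^{n}$ be not all zero. The elements
$v(\pi_{i}) + dv(x_{i})$, for $x_{i} \neq 0$, are pairwise distinct.
Let $i_{0}$ give the least of them, and choose $j$ with
$v(f_{j}(x_{i_{0}})) = dv(x_{i_{0}})$. Then the summand of
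$g_{j}(x_{1}, \dots, x_{s})$ with index $i_{0}$ has smaller value than
all the others, so the sum is not zero.
\end{proof}

Let $\mathbb L = \oplus_{i \ge 0} \mathbb L_{i}$ be the Lazard ring. It
is generated by the coefficients $a_{ij} \in \mathbb L_{i+j-1}$ of the
universal formal group law, and ring homomorphisms $\mathbb L \to A$
correspond to commutative one-dimensional formal group laws over $A$.
We write $[d](x)$ for the $d$-th multiple of $x$ under such a law. For
a field $F$ of characteristic zero, the algebraic cobordism groups
$\Omega_{\ast}(X)$ of quasi-projective $F$-schemes have the following
properties (see \cite{LM}, Sects.~1.2, 3.2, 3.5 and 4.1--4.4):

\medskip
(3.1) (a) $\Omega_{\ast}({\rm Spec}\,F) = \mathbb L$, and projective
morphisms induce $\mathbb L$-linear push-forward maps. A smooth
projective $F$-variety $Y$ has a class $[Y] \in \mathbb L_{\dim Y}$,
and $[{\rm Spec}\,F'] = [F' : F]$ for a finite extension $F'/F$;
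\par
(b) If $X$ is a closed subscheme of $Y$ with complement $U$, then the
sequence $\Omega_{\ast}(X) \to \Omega_{\ast}(Y) \to \Omega_{\ast}(U)$
is exact;
\par
(c) Vector bundles on smooth schemes have functorial Chern classes
satisfying the Whitney formula. The cobordism ring of $\mathbb P^{n-1}$
is $\mathbb L[h]/(h^{n})$, where $h = c_{1}(\mathcal O(1))$. We have
$c_{1}(\mathcal O(d)) = [d](h)$, and $h^{n-1}$ is the class of a
rational point;
\par
(d) (Generalized degree formula) Let $X$ be projective, and choose a
resolution $\widetilde Z$ of each subvariety $Z$ of $X$. Then the
classes $[\widetilde Z \to X]$ generate $\Omega_{\ast}(X)$ as an
$\mathbb L$-module. Hence, the image $I(X)$ of $\Omega_{\ast}(X)$ in
$\mathbb L$ is the ideal generated by the classes $[\widetilde Z]$;
\par
(e) The homomorphism $\mathbb L \to \mathbb Z$ corresponding to the law
$x + y - xy$ maps $[Y]$ to the Euler characteristic $\chi(Y, \mathcal
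O_{Y})$.

\medskip
The next lemma will be used twice, once for the prime $q$ and once for
the prime $2$. It makes no assumption on the singularities or the
dimension of $X$.

\begin{lemm}
\label{lemm3.3}
Let $F$ be a field of characteristic zero, $p$ a prime, and $\varphi
\colon \mathbb L \to \mathbb F_{p}$ the homomorphism corresponding to a
formal group law of finite height $r$. Let $X \subseteq \mathbb
P^{n-1}_{F}$ be defined by $R$ forms of degree $d$, where $n >
Rd_{p}^{\,r}$. Then $\varphi(I(X)) \neq \{0\}$.
\end{lemm}

\begin{proof}
On $U = \mathbb P^{n-1} \setminus X$, the given forms define a nowhere
vanishing section of $\mathcal O(d)^{\oplus R}$. By the Whitney
formula, the top Chern class $[d](h)^{R}$ of this bundle restricts to
zero on $U$. Put $j = n - 1 - Rd_{p}^{\,r} \ge 0$ and $\xi =
h^{j}[d](h)^{R}$. Then $\xi$ also restricts to zero on $U$, so it comes
from $\Omega_{\ast}(X)$, by (3.1) (b). Thus the push-forward $c \in
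\mathbb L$ of $\xi$ lies in $I(X)$.

For a law of height $r$ over $\mathbb F_{p}$, the series $[p](x)$
begins with a nonzero multiple of $x^{p^{r}}$. If $p \nmid e$, then
$[e](x)$ begins with $ex$. Hence, $[d](x)$ begins with
$ux^{d_{p}^{\,r}}$, for some $u \in \mathbb F_{p}^{\ast}$. The image of
$\xi$ in $\mathbb F_{p}[h]/(h^{n})$ is therefore $u^{R}h^{n-1}$. The
push-forward is $\mathbb L$-linear and maps $h^{n-1}$ to $1$, so
$\varphi(c) = u^{R} \neq 0$.
\end{proof}

Finally, we state the main theorem of \cite{ELW} in residue
characteristic zero, and the part of \cite{GHMS}, Theorem~1.3, that we
need:

\medskip
(3.2) Let $\Phi$ be a Henselian discretely valued field with an
algebraically closed residue field of characteristic zero, and $Y$ a
smooth proper $\Phi$-variety. Then the index of $Y$ divides $\chi(Y,
\mathcal O_{Y})$.

\medskip
(3.3) Let $\mathcal X \to W$ be a proper morphism of complex varieties,
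with $\dim W \ge 1$. Assume that no subvariety of $\mathcal X$
dominates $W$ with a rationally connected general fibre. Then there is
a morphism $D \to W$ from a smooth irreducible curve, such that
$\mathcal X \times_{W} D \to D$ has no section.

\section{\bf Proof of Theorem \ref{theo2.3}}

We begin with the case of an algebraically closed residue field. It
follows quickly from (3.2), and should be compared with the results on
indices of hypersurfaces in \cite{ELW}.

\begin{lemm}
\label{lemm4.1}
Let $\Lambda$ be an algebraically closed field of characteristic zero,
$q$ a prime, and $\kappa = \mathcal H_{q}(\Lambda)$. Then
$\nu_{\kappa}(d) \le d_{q}$, for every $d \in \mathbb N$.
\end{lemm}

\begin{proof}
Take $R$ forms of degree $d$ over $\kappa$ in $n > Rd_{q}$ variables.
Their coefficients lie in $\Phi = \Lambda^{(m)}$, for some $m$ prime to
$q$. Let $X \subseteq \mathbb P^{n-1}_{\Phi}$ be their common zero
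scheme. Over $\mathbb F_{q}$, the law $x + y - xy$ has height $1$,
since $[q](x) = 1 - (1-x)^{q} = x^{q}$. By Lemma \ref{lemm3.3} and
(3.1) (d), (e), some subvariety of $X$ has a resolution $Y$ with $q
\nmid \chi(Y, \mathcal O_{Y})$. The field $\Phi$ satisfies the
conditions of (3.2), so $Y$ has a closed point of degree $e$ prime to
$q$. Up to isomorphism, the only extension of $\Phi$ of degree $e$ is
$\Phi(t^{1/me})$, and it is contained in $\Lambda^{(me)} \subset
\kappa$. Hence, $X(\kappa) \neq \varnothing$.
\end{proof}

We now prove Theorem \ref{theo2.3}. As $d\mathbb Z_{(q)} = d_{q}\mathbb
Z_{(q)}$, the elements $t^{i}$, $0 \le i < d_{q}$, have pairwise
distinct values modulo $dv(K)$. The lower bound is thus a consequence
of Lemma \ref{lemm3.2}.

By definition, $K$ is algebraic over $k(t)$, so Lemma \ref{lemm3.1}
yields
$$\nu_{K}(d) \le \nu_{k(t)}(d) \le d\,\nu_{k}(d).$$
On the other hand, $K$ contains $\kappa = \mathcal H_{q}(\Lambda)$.
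Since $\kappa$ is algebraic over $\Lambda(t)$, and $y$, $t$ are
algebraically independent over $\Lambda$, the element $y$ is
transcendental over $\kappa$. Moreover, $K$ is algebraic over
$\Lambda(y, t)$, because $k$ is algebraic over $\Lambda(y)$. Hence, $K$
is algebraic over $\kappa(y)$, and Lemmas \ref{lemm3.1} and
\ref{lemm4.1} give
$$\nu_{K}(d) \le \nu_{\kappa(y)}(d) \le d\,\nu_{\kappa}(d) \le
d\,d_{q}.$$
This proves Theorem \ref{theo2.3}. \qed

\begin{rema}
\label{rema4.2}
Suppose that $k$ is not algebraically closed. Then neither of the two
upper bounds alone gives an exponent below $2$. The first is at least
$d^{2}$ when $k$ has an extension of degree $d$, as the norm form
shows. The second equals $d^{2}$ when $d$ is a power of $q$. We shall
choose $k$ so that the two bounds are never both close to $d^{2}$ for
large $d$.
\end{rema}

\section{\bf Forms over some algebraic extensions of $\Lambda(y)$}

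The purpose of this section is to prove the following:

\begin{prop}
\label{prop5.1}
Let $q$ be an odd prime and $r$ an integer with $2^{r} > q$. Then there
exist a countable algebraically closed field $\Lambda \subset \mathbb
C$, an algebraic extension $k$ of $\Lambda(y)$, and a binary form $G$
of degree $2q$ over $k$, such that:
\par
{\rm (a)} $\nu_{k}(d) \le d_{2}^{\,r}$, for every $d \in \mathbb N$;
\par
{\rm (b)} The form $X_{2}^{2q} - G(X_{0}, X_{1})$ is anisotropic over
$k$.
\end{prop}

For a binary form $G$ of degree $2q$ without repeated factors over a
field $F$ of characteristic zero, let $H_{G}$ be the curve $w^{2} =
G(X_{0}, X_{1})$ in the weighted projective plane $\mathbb P(1,1,q)$.
It is a smooth hyperelliptic curve of genus $q - 1$. Denote by $P_{G}$
the component ${\rm Pic}^{1}$ of its Picard scheme. This is a torsor
under the Jacobian $J$ of $H_{G}$. Its class in $H^{1}(F, J)$ is killed
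by $2$, since the hyperelliptic class is a rational point of ${\rm
Pic}^{2}$. A nontrivial zero $(x_{0}, x_{1}, x_{2})$ of $X_{2}^{2q} -
G$ has $(x_{0}, x_{1}) \neq (0,0)$, so it gives a point $(x_{0} : x_{1}
: x_{2}^{q})$ of $H_{G}$, and hence of $P_{G}$. Therefore:

\medskip
(5.1) If $F'/F$ is a field extension with $P_{G}(F') = \varnothing$,
then $X_{2}^{2q} - G(X_{0}, X_{1})$ is anisotropic over $F'$.

\medskip
It is the torsor $P_{G}$ that we keep nontrivial along the tower. Our
first lemma is a special case of (3.3); sharper results of this kind
are due to Graber and Starr \cite{GS}.

\begin{lemm}
\label{lemm5.2}
Let $W$ be a smooth quasi-projective complex variety of positive
dimension, and $\mathcal P \to W$ a smooth projective morphism whose
closed fibres are isomorphic to abelian varieties. If $\mathcal P \to
W$ has no rational section, then there is a morphism $D \to W$ from a
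smooth irreducible curve, such that $\mathcal P \times_{W} D \to D$ has
no rational section.
\end{lemm}

\begin{proof}
An abelian variety contains no rational curve. A subvariety of
$\mathcal P$ dominating $W$ with a rationally connected general fibre
would thus have a single point as its general fibre. It would map
birationally to $W$ and define a rational section. Hence (3.3) applies.
A rational section over the smooth curve $D$ extends to a section, by
properness, so the lemma follows.
\end{proof}

\begin{lemm}
\label{lemm5.3}
There exist a finite extension $F$ of $\mathbb C(y)$ and a binary form
$G$ of degree $2q$ over $F$, without repeated factors, such that
$P_{G}(F) = \varnothing$.
\end{lemm}

\begin{proof}
Take indeterminates $a_{1}, \dots, a_{2q}, s$, and put $L = \mathbb
C(a_{1}, \dots, a_{2q})$ and
$$G_{0} = X_{0}^{2q} + a_{1}X_{0}^{2q-1}X_{1} + \dots +
a_{2q}X_{1}^{2q}.$$
We first show that $P_{sG_{0}}$ has no point over $L(s)$.

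Let $\sigma^{2} = s$, let $\tau$ be the nontrivial automorphism of
$L(\sigma)/L(s)$, and let $\iota$ be the hyperelliptic involution of
$H_{G_{0}}$. The substitution $w \mapsto w/\sigma$ is an isomorphism
$H_{sG_{0}} \to H_{G_{0}}$ over $L(\sigma)$, and its $\tau$-conjugate
is its composition with $\iota$. An $L(s)$-point of $P_{sG_{0}}$
therefore yields $\lambda \in P_{G_{0}}(L(\sigma))$ with $\tau\lambda =
\iota\lambda$. Every rational map from the line to $P_{G_{0}}$ is
constant, so $\lambda \in P_{G_{0}}(L)$ and $\iota\lambda = \lambda$.
For any class $\lambda$ of degree $1$, the sum $\lambda + \iota\lambda$
is the hyperelliptic class $\eta$. Hence, $2\lambda = \eta$.

Let $Q_{1}, \dots, Q_{2q}$ be the Weierstrass points of $H_{G_{0}}$
over an algebraic closure of $L$. By the usual description of the
points of order $2$ on a hyperelliptic Jacobian (\cite{Mu}, Ch.~IIIa,
Sect.~2), the solutions of $2\lambda = \eta$ are the classes
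$$\lambda_{S} = \sum_{i \in S} Q_{i} - \frac{|S| - 1}{2}\,\eta, \qquad
S \subset \{1, \dots, 2q\}, \ |S| \ {\rm odd}.$$
Here $\lambda_{S} = \lambda_{S'}$ if and only if $S'$ is $S$ or its
complement. The absolute Galois group of $L$ acts on the points $Q_{i}$
through the full symmetric group. As $2q \ge 6$, this group preserves
no partition of $\{1, \dots, 2q\}$ into two nonempty parts. So no
$\lambda_{S}$ is defined over $L$, which proves our claim.

Now let $W \subset \mathbb A^{2q+1}_{\mathbb C}$ be the open set where
$s$ and the discriminant of $G_{0}$ are nonzero. The equation $w^{2} =
sG_{0}$ defines a smooth projective family of curves over $W$. Its
relative ${\rm Pic}^{1}$ is smooth and projective over $W$ and commutes
with base change (\cite{BLR}, Ch.~9). We have shown that it has no
rational section. Choose $D \to W$ as in Lemma \ref{lemm5.2}, and take
$F = \mathbb C(D)$, with $G$ the pull-back of $sG_{0}$.
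\end{proof}

The next two lemmas show that a system of forms in sufficiently many
variables can be solved without splitting the torsor. The first one
does this over a function field, and the second one passes to a finite
extension.

\begin{lemm}
\label{lemm5.4}
Let $F$ be a field of characteristic zero, and $P$ a torsor of order
$2$ under an abelian variety over $F$ of dimension less than $2^{r} -
1$. Let $X \subseteq \mathbb P^{n-1}_{F}$ be defined by $R$ forms of
degree $d$, where $n > Rd_{2}^{\,r}$. Then $X$ has a subvariety $Z$
with $P(F(Z)) = \varnothing$.
\end{lemm}

\begin{proof}
The formal group law with logarithm $\sum_{i \ge 0}
2^{-i}x^{2^{ri}}$ is defined over $\mathbb Z_{(2)}$, and its reduction
modulo $2$ has height $r$ (this is Honda's law, see \cite{Ha}). Let
$\varphi \colon \mathbb L \to \mathbb F_{2}$ correspond to this
reduction. All exponents in the logarithm are congruent to $1$ modulo
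$2^{r} - 1$, so the same is true of the total degrees of the monomials
occurring in the law. Thus $\varphi(a_{ij}) = 0$ unless $2^{r} - 1$
divides $i + j - 1$. It follows that $\varphi(\mathbb L_{i}) = \{0\}$
for $0 < i < 2^{r} - 1$.

We claim that $\varphi(I(P)) = \{0\}$. By (3.1) (d), the ideal $I(P)$
is generated by the classes of resolutions of the subvarieties of $P$.
Those of positive dimension are killed by $\varphi$, since $\dim P <
2^{r} - 1$. The class of a closed point of $P$ is its degree. By
restriction and corestriction, this degree is divisible by the order of
$P$, so it is even. This proves the claim.

Suppose now that $P(F(Z)) \neq \varnothing$ for every subvariety $Z$ of
$X$. Then each $Z$ has a rational map to $P$. Resolving the closure of
its graph, we get a resolution $\widetilde Z$ of $Z$ with a morphism
$\widetilde Z \to P$, so that $[\widetilde Z] \in I(P)$. Applying (3.1)
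(d) to these resolutions, we find that $I(X) \subseteq I(P)$. Hence
$\varphi(I(X)) = \{0\}$, contrary to Lemma \ref{lemm3.3}.
\end{proof}

\begin{lemm}
\label{lemm5.5}
Let $F$ be a finite extension of $\mathbb C(y)$, $P$ a torsor under an
abelian variety over $F$, and $Z$ an $F$-variety with $P(F(Z)) =
\varnothing$. Then $Z$ has a closed point $z$ with $P(F(z)) =
\varnothing$.
\end{lemm}

\begin{proof}
Write $F = \mathbb C(B)$, for a smooth affine curve $B$. After
shrinking $B$, we can extend $P$ to a smooth projective morphism
$\mathcal P \to B$ whose closed fibres are isomorphic to abelian
varieties. Choose a smooth affine complex variety $W$ with a dominant
morphism $W \to B$ whose generic fibre is a nonempty open subset of
$Z$. As $\mathbb C(W) = F(Z)$, the morphism $\mathcal P \times_{B} W
\to W$ has no rational section. By Lemma \ref{lemm5.2}, there is a
morphism $D \to W$ from a smooth irreducible curve, such that $\mathcal
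P \times_{B} D \to D$ has no rational section.

The composition $D \to B$ is not constant, for otherwise $\mathcal P
\times_{B} D$ would be the product of $D$ with a fibre of $\mathcal P$
and would have sections. Hence, the generic point of $D$ maps to a
point $z$ of $Z$, with $F \subseteq F(z) \subseteq \mathbb C(D)$. The
extension $\mathbb C(D)/F$ is finite, so $z$ is closed. Finally,
$P(F(z)) \subseteq P(\mathbb C(D)) = \varnothing$.
\end{proof}

We now prove Proposition \ref{prop5.1}. Call a system of $R$ forms of
degree $d$ in $n$ variables admissible if $n > Rd_{2}^{\,r}$. Take $F$
and $G$ as in Lemma \ref{lemm5.3}, and put $P = P_{G}$. Then $\dim P =
q - 1 < 2^{r} - 1$, and $P$ has order $2$ over every extension of $F$
in which it has no point. Lemmas \ref{lemm5.4} and \ref{lemm5.5}
together give the following:

\medskip
(5.2) Let $F'/F$ be a finite extension with $P(F') = \varnothing$. Then
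every admissible system over $F'$ has a nontrivial zero in some finite
extension $F''/F'$ with $P(F'') = \varnothing$.

\medskip
We iterate (5.2) inside a fixed algebraic closure of $F$. To have only
countably many systems to deal with, we construct finite extensions $F
= F_{1} \subseteq F_{2} \subseteq \dots$ with $P(F_{j}) = \varnothing$,
together with countable algebraically closed subfields $\Lambda_{1}
\subseteq \Lambda_{2} \subseteq \dots$ of $\mathbb C$. Let $k_{j}$
denote the set of elements of $F_{j}$ that are algebraic over
$\Lambda_{j}(y)$. It is a countable field containing $\Lambda_{j}(y)$,
and it contains any prescribed finite subset of $F_{j}$ if
$\Lambda_{j}$ is taken large enough.

Choose $\Lambda_{1}$ so that $k_{1}$ contains the coefficients of $G$.
Whenever $k_{j}$ has been defined, enumerate the admissible systems
over it as $S_{j,1}, S_{j,2}, \dots$. To pass from $j$ to $j + 1$,
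write $j = 2^{a-1}(2b - 1)$ with $a, b \in \mathbb N$. Since $a \le j$,
the system $S_{a,b}$ has already been defined, and its coefficients lie
in $F_{j}$. By (5.2), it has a nontrivial zero in a finite extension
$F_{j+1}/F_{j}$ with $P(F_{j+1}) = \varnothing$. Choose $\Lambda_{j+1}
\supseteq \Lambda_{j}$ so that the coordinates of this zero lie in
$k_{j+1}$.

Put $\Lambda = \bigcup_{j} \Lambda_{j}$ and $k = \bigcup_{j} k_{j}$.
Then $\Lambda$ is countable and algebraically closed, and $k$ is an
algebraic extension of $\Lambda(y)$. Every admissible system over $k$
is one of the $S_{a,b}$, so it has a nontrivial zero in $k$. This is
assertion (a). By (5.1), the form $X_{2}^{2q} - G$ is anisotropic over
every $F_{j}$, and hence over $k$. This is assertion (b), so
Proposition \ref{prop5.1} is proved. \qed

\section{\bf Proofs of Theorems \ref{theo2.1} and \ref{theo2.2}}

We first prove Theorem \ref{theo2.2}. Take $k$ and $G$ as in
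Proposition \ref{prop5.1}, and let $K = \mathcal H_{q}(k)$, with its
$t$-adic valuation $v$. Then $K$ is countable and Henselian, with
residue field $k$ and value group $\mathbb Z_{(q)}$. Assertion (a)
follows from Theorem \ref{theo2.3} and Proposition \ref{prop5.1} (a).

The values of $1, t, \dots, t^{q-1}$ are pairwise distinct modulo
$2qv(K) = q\mathbb Z_{(q)}$. By Lemma \ref{lemm3.2} and Proposition
\ref{prop5.1} (b), the form
$$\sum_{i=0}^{q-1} t^{i}\bigl(X_{i,2}^{2q} - G(X_{i,0},
X_{i,1})\bigr)$$
is anisotropic over $K$. It has degree $2q$ and $3q$ variables. This
proves (b), and also the lower bound in (c).

For the upper bound, note that the minimum of two positive numbers does
not exceed any weighted geometric mean of them, and that $d_{2}d_{q}$
divides $d$. Hence,
$$\min\{d_{2}^{\,r}, d_{q}\} \ \le \
(d_{2}^{\,r})^{1/(r+1)}\,d_{q}^{\,r/(r+1)} \ = \
(d_{2}d_{q})^{r/(r+1)} \ \le \ d^{\,r/(r+1)}.$$
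Together with (a), this gives the following, which completes the proof
of (c):

\medskip
(6.1) $\nu_{K}(d) \le d^{\,2 - 1/(r+1)}$, for every $d \in \mathbb N$.

\medskip
By (6.1) and Lemma \ref{lemm3.1} (a), $\nu_{L}(d) < d^{2}$ for every
finite extension $L/K$ and all $d \ge 2$. The reduced norm of a central
division $L$-algebra of degree $d$ is an anisotropic form of degree $d$
in $d^{2}$ variables, so the Brauer group of $L$ is trivial. As $K$ is
not algebraically closed, its absolute Galois group has cohomological
dimension $1$ (\cite{Se}, Ch.~II, 3.1). The same argument applies to
$k$, since $\nu_{k}(d) \le d$ by Lemma \ref{lemm3.1}. Moreover,
$\nu_{k}(d) = 1$ for odd $d$, so $k$ has no proper extension of odd
degree. By Sylow's theorem, its absolute Galois group is a
pro-$2$-group, and it is free because its cohomological dimension is at
most $1$ (\cite{Se}, Ch.~I, 4.2). Theorem \ref{theo2.2} is proved.
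\qed

\medskip
We turn to Theorem \ref{theo2.1}. Let $E_{1}$ be the field $K$ just
constructed, for $q = 3$ and $r = 2$, and put $E_{m+1} = E_{m}(t_{m})$
for indeterminates $t_{1}, t_{2}, \dots$. By (6.1) and Lemma
\ref{lemm3.1} (b),
$$\nu_{E_{m}}(d) \le d^{\,m-1}\nu_{E_{1}}(d) \le d^{\,m + 2/3}, \qquad
d \in \mathbb N,$$
so $\delta(E_{m}) \le m + 2/3$. Over $E_{1}$, there is an anisotropic
sextic form in $9$ variables. Lemma \ref{lemm3.2}, applied to the
$t_{m}$-adic valuation of $E_{m+1}$ and the elements $1, t_{m}, \dots,
t_{m}^{5}$, multiplies the number of variables by $6$ at each step.
Hence, there is an anisotropic sextic form over $E_{m}$ in $9 \cdot
6^{m-1}$ variables, and
$$\delta(E_{m}) \ge \log_{6}(9 \cdot 6^{m-1}) = m + \log_{6}(3/2).$$
Theorem \ref{theo2.1} is proved. \qed

\begin{rema}
\label{rema6.1}
Theorem \ref{theo2.2} {\rm (d)} implies that all Brauer $p$-dimensions
and absolute Brauer $p$-dimensions of $K$, in the sense of \cite{Ch1},
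are zero. The fields $E_{m}$ satisfy ${\rm ddim}(E_{m}) = m + 1$, so
the usual Diophantine dimension overestimates the true exponent by at
least $1/3$.
\end{rema}

Our argument places $\delta(E_{1})$ in the interval $[\log_{6}9, 5/3]$,
where $\log_{6}9 = 1.226\dots$, but does not determine it. It would be
of interest to know whether every real number $\alpha \ge 1$ is the
real Diophantine dimension of some field, and whether non-integral
values occur in positive characteristic.

\end{document}
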